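\documentclass[a4paper,10pt]{amsart}
\usepackage[top=80pt,bottom=65pt,left=70pt,right=70pt]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cXb}{\overline{\mathcal{X}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\bx}{\mathbf{x}}
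\newcommand{\ee}{\mathrm{e}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On special cycles and the theta lift of torsion classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F27, 11F33, 11F46, 11F75}
\keywords{Special cycles, Torsion classes, Siegel modular forms}

\begin{abstract}
We prove that the Kudla--Millson generating series of special cycles of codimension two, on a hyperbolic orbifold of odd dimension attached to an integral quadratic form, is a Siegel cusp form with coefficients in the integral cohomology. Only the level is inverted, so torsion is retained. For Bianchi orbifolds this gives a Hecke-equivariant theta lift from torsion classes to Siegel cusp forms of weight two modulo $p$. The lift is non-zero at every maximal ideal, prime to the level, in the support of the winding element.
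\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $F$ be an imaginary quadratic field with ring of integers $\cO$ and discriminant $d_F$. Fix a non-zero ideal $\fn\subseteq\cO$ and put $\Delta:=2|d_F|\Nm(\fn)$. Write $\HH$ for hyperbolic $3$-space and $K\subseteq\PGL_2(\widehat\cO)$ for the subgroup of matrices whose lower left entry is divisible by $\fn$. We study the Bianchi orbifold
$$
Y:=\PGL_2(F)\backslash\big(\HH\times\PGL_2(\A_{F,f})/K\big)
$$
and the ring $\T$ of endomorphisms of $H^2(Y,\Z)$ generated by the Hecke operators $T_\fl$ for primes $\fl\nmid\Delta$. The geodesic joining $0$ to $\infty$ has a class $e\in H^2(Y,\Z)$, the \textit{winding element}. With $6$ inverted, it is Poincar\'e dual to the modular symbol $\{0,\infty\}$. For a prime $\ell\nmid\Delta$, let $f$ be its residue degree in $F$ and put
$$
\cP_\ell(X):=\prod_{\fl\mid\ell}\big(1-T_\fl X^{f}+\ell^fX^{2f}\big)\in\T[X].
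$$

Harris, Soudry and Taylor \cite{HST} used the theta correspondence to lift Bianchi cusp forms to Siegel cusp forms of weight two whose spinor polynomials are the $\cP_\ell$ (see also \cite{BDPS}). Kudla and Millson \cite{KM} showed that the Fourier coefficients of such lifts are periods over special geodesics. Both works are analytic and see only $H^2(Y,\C)$. However, this space is usually very small, while the torsion of $H^2(Y,\Z)$ is large. One expects torsion classes to obey functoriality too \cite{CV}. Scholze \cite{Sch} attached Galois representations $\rho_\m$ to maximal ideals $\m$ of $\T$, by an argument that passes through unitary groups and infinite level at $p$. To our knowledge, the theta lift itself has not been defined on torsion classes. We construct it here. Let $R_N:=\Z[1/N,\zeta_N]$, and let $\cQ_\ell(X)$ be the spinor polynomial of genus two, whose coefficients are Hecke operators (\textsection\ref{sec:hecke}).

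\begin{thm}[Main theorem]\label{thm:main}
There are an integer $N$ with the same prime factors as $\Delta$ and a Siegel cusp form $\Theta$ of genus two, weight two and level $\Gamma_1(N)$, with coefficients in $H^2(Y,R_N)$, such that
\begin{enumerate}
\item one of the Fourier coefficients of $\Theta$ is $e$;
\item $\cQ_\ell(X)\Theta=\cP_\ell(X)\Theta$ for every prime $\ell\nmid\Delta$.
\end{enumerate}
Moreover, let $\m$ be a maximal ideal of $\T$ with $\Delta\notin\m$, such that $e\neq0$ in the localization $H^2(Y,\Z)_\m$. Then, over a finite extension of $\T/\m$, there is a non-zero Siegel cusp eigenform of weight two and level $\Gamma_1(N)$ whose spinor polynomial at every $\ell\nmid\Delta$ is $\cP_\ell(X)\bmod\m$.
\end{thm}

Modular forms are meant in the sense of Katz (see Notation \ref{sec:notation}). The ideal $\m$ is not assumed to come from characteristic zero. In Galois terms, the last assertion says that the representation induced from $\rho_\m$ to $\Q$ is modular of weight two and of level prime to the residue characteristic.

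In \textsection\ref{sec:formal}, we give a criterion for a formal $q$-series with torsion coefficients to be a Siegel modular form. In \textsection\ref{sec:theta}, we obtain Jacobi forms with integral coefficients from the indefinite theta series of Zwegers. These two ingredients yield the following integral form of the theorem of Kudla and Millson in \textsection\ref{sec:cycles}. It concerns codimension two, the first degree in which the cohomology can have torsion.

\begin{thm}\label{thm:modularity}
Let $L$ be an even lattice of signature $(n,1)$, where $n\geq3$ is odd, and let $N\geq3$ be a multiple of its level. Let $\Gamma$ be a subgroup of finite index in $\mathrm{O}^+(L)$ and let $w:(L^\vee/L)^2\to R_N$ be $\Gamma$-invariant. Then the generating series
$$
\Theta_w:=\sum_{T>0}Z(T,w)\,q^T
$$
of special cycles of codimension two is a Siegel cusp form of weight $(n+1)/2$ and level $\Gamma(N)$ with coefficients in $H^2(\Gamma\backslash\HH^n,R_N)$. The map $w\mapsto\Theta_w$ is equivariant for the Weil representation of $\Sp_4(\Z)$.
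\end{thm}

The passage through Fourier--Jacobi coefficients is modelled on Zhang's approach \cite{Zh} to Kudla's conjecture for Chow groups with complex coefficients, which was completed by Bruinier \cite{Br} and Raum \cite{Ra} in genus two and by Bruinier--Raum \cite{BR} in general. What makes it work for torsion is the following observation. A Fourier--Jacobi coefficient of $\Theta_w$ is pushed forward from the \emph{first} cohomology of hypersurfaces, and that group is torsion-free.

In \textsection\ref{sec:hecke}, we prove the Hecke relation by counting lattices. In \textsection\ref{sec:proof}, we isolate $e$ as a Fourier coefficient and deduce Theorem \ref{thm:main}. The hypothesis on $\m$ can be weakened (Remark \ref{rem:other}), but we do not prove that every $\m$ has a non-zero lift.

\subsection{Notation}\label{sec:notation}
We put $\ee(t):=\exp(2\pi it)$. Points of the Siegel upper half space are written $Z=\left(\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right)$. For a binary quadratic form $T=[a,b,c]$, identified with its symmetric matrix, we put $q^T:=\ee(\tr TZ)=\ee(a\tau+bz+c\tau')$.

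The subgroup $P\subset\Sp_4(\Z)$ is generated by the elements $n(b):=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ with $b$ symmetric, and $m(u):=\diag(u,{}^tu^{-1})$ with $u\in\GL_2(\Z)$. In weight $k$ it acts on $q$-series by
$$
q^T|n(b)=\ee(\tr Tb)\,q^T\quad\text{and}\quad q^T|m(u)=\det(u)^k\,q^{T\circ u}.
$$
Let $\sigma$ be the element $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ of the copy of $\SL_2(\Z)$ acting on $\tau$. The Jacobi group $J$ is generated by $\sigma$, the $n(b)$, and the $m(u)$ with $u$ lower triangular and unipotent. The group $\Gamma_1(N)$ consists of the elements of $\Gamma_0(N)\subset\Sp_4(\Z)$ whose upper left block is $1$ modulo $N$.

Let $N\geq3$ and $R:=R_N\subset\C$. Let $\cX/R$ be the moduli scheme of principally polarized abelian surfaces with symplectic level $N$ structure, and let $\omega$ be its Hodge line bundle. A \textit{modular form} of weight $k$ and level $\Gamma(N)$ with coefficients in an $R$-module $A$ is a section of $\omega^k\otimes_RA$. It has a $q$-expansion $\sum c(T)q^T$, where $c(T)\in A$, $T\geq0$ and $NT$ is integral. It is \textit{cuspidal} if the expansions of all its $\Sp_4(\Z)$-translates involve only $T>0$. The \textit{$q$-expansion principle} \cite[V.1]{FC} says that the expansion determines the form, and that the form has coefficients in any submodule containing all the $c(T)$.

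The cohomology of an orbifold $\Gamma\backslash\HH^n$ means $\Gamma$-equivariant cohomology, so it equals the cohomology of $\Gamma$. A locally finite $\Gamma$-invariant sum of co-oriented closed submanifolds of codimension $r$ has a class in $H^r(\Gamma\backslash\HH^n,\Z)$.

\section{Formal Fourier--Jacobi series}\label{sec:formal}
Throughout this section $N\geq3$ and $R=R_N$. Let $\cXb$ be the toroidal compactification of $\cX$ given by the second Voronoi decomposition. We recall the facts that we need from \cite[IV.6, V.1, V.5]{FC}.

\begin{enumerate}
\item[(a)] The scheme $\cXb$ is smooth and projective over $R$, its boundary $D$ is a relative normal crossings divisor, and $\omega$ extends. The group $\Sp_4(\Z/N\Z)$ acts transitively on the components of $D$ and on its triple points. In each fibre, every double curve of $D$ passes through a triple point.
\item[(b)] The completion of $\cXb$ along the standard triple point $x_0$ has ring $R[[t_1,t_2,t_3]]$, where $D$ is given by $t_1t_2t_3=0$ and
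$$
q^T=t_1^{NT(1,0)}\,t_2^{NT(0,1)}\,t_3^{NT(1,1)}.
$$
The $q$-expansion of a form is its expansion at $x_0$. The elements of $P$ fixing $x_0$ permute the three branches transitively.
\item[(c)] Let $D_0$ be the component with branch $t_2=0$, and let $D_0^\circ$ be the complement of the double curves in it. Its stabilizer is the image of $\pm J$. The scheme $D_0^\circ$ is the universal elliptic curve with level $N$ structure, and the completion of $\cXb$ along it is that of a line bundle along its zero section. Accordingly, the sections of $\omega^k\otimes A$ on this completion form a product
$$
\prod_{m\in\frac1N\Z,\ m\geq0}J_{k,m}(A),\quad\text{where}\quad J_{k,m}(A):=H^0(D_0^\circ,\cL_{k,m}\otimes_RA)
$$
for certain line bundles $\cL_{k,m}$.
\end{enumerate}

An element of $J_{k,m}(A)$ has a $q$-expansion at $x_0$. The $q$-expansion principle holds for it, because the fibres of $D_0^\circ$ over $R$ are smooth and geometrically irreducible. In particular, let $\phi(\tau,z)$ be a holomorphic Jacobi form of weight $k$ and index $m$ for $J\cap\Gamma(N)$ with Fourier coefficients in $R$. Then $\phi(\tau,z)\ee(m\tau')$ defines an element of $J_{k,m}(R)$, compatibly with the action of $J$ (cf.\ \cite{Kr}).

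\begin{thm}\label{thm:formal}
Let $A$ be a finitely generated $R$-module, and let $W$ be a right $R[\Sp_4(\Z/N\Z)]$-module. Let $w\mapsto f_w$ be an $R$-linear map from $W$ to formal series $\sum_{T\geq0}c(T)q^T$ with $c(T)\in A$ and $NT$ integral. Assume that
\begin{enumerate}
\item $f_w|\gamma=f_{w|\gamma}$ for all $\gamma\in P$;
\item there are $J$-equivariant linear maps $\phi_m:W\to J_{k,m}(A)$ such that $f_w=\sum_m\phi_m(w)$ as $q$-series.
\end{enumerate}
Then $f_w$ is the expansion of a modular form $F_w$ of weight $k$ and level $\Gamma(N)$ with coefficients in $A$. Moreover $F_w|\gamma=F_{w|\gamma}$ for all $\gamma\in\Sp_4(\Z)$.
\end{thm}

\begin{rem}
Over $\C$, this is the theorem of \cite{Br, Ra}. The cohomological method below is also known: it appears in \cite{BR2} and, over $\Z$, in \cite{FM}. We include a proof because we need level structures together with torsion coefficients.
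\end{rem}

We first establish a Lefschetz property of the boundary.

\begin{lem}\label{lem:lefschetz}
Let $A$ be a finite $R$-module or a finite-dimensional vector space over $\mathrm{Frac}(R)$, and put $\cF:=\omega^k\otimes A$. Then
$$
H^0(\cXb,\cF)\simeq\varprojlim_jH^0\big(\cXb,\cF/\cF(-jD)\big).
$$
\end{lem}
\begin{proof}
It suffices to show that the inverse systems $H^i(\cXb,\cF(-jD))$ are pro-zero for $i=0,1$. This property is stable under extensions of $A$, so we may assume that $A$ is a residue field $\kappa$ of $R$. The spaces are then finite-dimensional. By Serre duality, the direct limit of their duals is $H^{3-i}(\cX_\kappa,\Omega^3\otimes\omega^{-k})$. We claim that every coherent sheaf $\mathcal G$ on $\cX_\kappa$ that is locally free has no cohomology in degrees $\geq2$.

Let $E\subset\cX_\kappa$ be the divisor of products of elliptic curves. It is the image under a finite map of finitely many copies of $Y(N)\times Y(N)$. Its complement is the image under a finite map of the moduli space of smooth curves of genus two with level structure, which is affine in every characteristic \cite{Ig}. By Chevalley's theorem, both $E$ and its complement are affine. So neither $\mathcal G':=\varinjlim\mathcal G(jE)$ nor $\mathcal G'/\mathcal G$ has higher cohomology. The claim follows from the long exact sequence.
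\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
Since $R$ is a Dedekind domain, $A$ embeds in the sum of a finite module and a vector space over $\mathrm{Frac}(R)$. By the $q$-expansion principle, we may therefore assume that $A$ is as in Lemma \ref{lem:lefschetz}.

By (c), the family $(\phi_m(w))_m$ is a section $s_w$ of $\cF$ on the completion along $D_0^\circ$. The map $w\mapsto s_w$ is $J$-equivariant. It is also equivariant for $-1\in P$, by (1) and the injectivity of the $q$-expansion. So there is a unique family of sections $F_w$ on the completions along all the translates of $D_0^\circ$ such that $F_w=s_w$ along $D_0^\circ$ and $F_w|\gamma=F_{w|\gamma}$ for all $\gamma$. Fix $j\geq1$. Then $F_w$ gives a section of $\cF_j:=\cF/\cF(-jD)$ away from the double curves, and we have to extend it across them.

We first work at $x_0$. By (b), the series $f_w$ belongs to $A[[t_1,t_2,t_3]]$. By (2), the expansion of $F_w$ on the branch $t_2=0$ is $f_w$. Let $\gamma\in P$ fix $x_0$. On that same branch, $F_w|\gamma=F_{w|\gamma}$ has expansion $f_{w|\gamma}=f_w|\gamma$. Hence $F_w$ has expansion $f_w$ on all three branches. In other words, $F_w$ extends after pull-back to the completed local ring at $x_0$, in each fibre on which $\cF$ is supported. By faithful flatness, it extends to a neighbourhood of $x_0$.

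By equivariance, $F_w$ extends near every triple point. By (a), it is then defined outside finitely many closed points. As $\cF_j$ is Cohen--Macaulay of dimension two, $F_w$ extends everywhere. These extensions are unique, so they are compatible as $j$ varies and they remain equivariant. Lemma \ref{lem:lefschetz} now gives a global section, whose expansion at $x_0$ is $f_w$.
\end{proof}

\section{Indefinite theta series}\label{sec:theta}
Let $L$, $N$ and $\Gamma$ be as in Theorem \ref{thm:modularity}, and put $k:=(n+1)/2$ and $V:=L\otimes\Q$. We write $(\cdot,\cdot)$ for the bilinear form and $Q(x):=(x,x)/2$. Let $\HH^n$ be one sheet of the hyperboloid $Q=-1$ in $V\otimes\R$. The group $\mathrm{O}^+(L)$ is the stabilizer of this sheet in $\mathrm{O}(L)$. For a pair $\bx=(x,y)$ of vectors, put $T(\bx):=[Q(x),(x,y),Q(y)]$.

The Weil representation is the right action of $\Sp_4(\Z)$ on functions on $(L^\vee/L)^2$ given by
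\begin{gather*}
(w|n(b))(\bx)=\ee(\tr T(\bx)b)\,w(\bx),\qquad (w|m(u))(\bx)=\det(u)^{k-1}w(\bx u^{-1}),\\
(w|\sigma)(x,y)=\frac{\ee(-(n-1)/8)}{\sqrt{|L^\vee/L|}}\sum_{x'\in L^\vee/L}\ee(-(x,x'))\,w(x',y).
\end{gather*}
These are the transformation formulas for the theta series of a positive definite lattice with the same discriminant form. Since the rank is even, the action factors through $\Sp_4(\Z/N\Z)$ (cf.\ \cite[Ch.~1]{An}). By Milgram's formula it preserves $R$-valued functions. It commutes with $\mathrm{O}(L)$, so it preserves the module $W$ of $\Gamma$-invariant $R$-valued functions.

Fix $y\in L^\vee$ with $m:=Q(y)>0$. Let $\HH_y$ be the hyperplane of $\HH^n$ orthogonal to $y$ and let $\Gamma_y$ be the stabilizer of $y$. Choose $c\in\HH_y$ that is not orthogonal to any $x\in V\setminus\Q y$. For $\gamma\in\Gamma_y$ and $w\in W$, put
\begin{equation}\label{eq:psi}
\Psi_{y,\gamma}(w):=\frac12\sum_{x\in L^\vee}\big(\sgn(x,\gamma c)-\sgn(x,c)\big)\,w(x,y)\,q^{T(x,y)}.
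\end{equation}

\begin{prop}\label{prop:jacobi}
The series \eqref{eq:psi} defines a $J$-equivariant linear map $\Psi_{y,\gamma}:W\to J_{k,m}(R)$.
\end{prop}
\begin{proof}
We use the following result of Zwegers \cite[Ch.~2]{Zw}. Let $c_1,c_2\in\HH^n$, $\mu\in L^\vee/L$, $\zeta\in V\otimes\C$ and $v:=\mathrm{Im}\,\tau$. Put $E_c(x):=2\int_0^{\sqrt v\,(x,c)}\exp(-\pi t^2)\,dt$. Then the series
$$
\vartheta_\mu(\tau,\zeta):=\sum_{x\in\mu+L}(E_{c_2}-E_{c_1})\big(x+v^{-1}\mathrm{Im}\,\zeta\big)\,\ee\big(Q(x)\tau+(x,\zeta)\big)
$$
converges absolutely and locally uniformly, and
\begin{equation}\label{eq:zwegers}
\vartheta_\mu\Big(-\frac1\tau,\frac\zeta\tau\Big)=\frac{\ee(-(n-1)/8)\,\tau^k}{\sqrt{|L^\vee/L|}}\,\ee\Big(\frac{Q(\zeta)}\tau\Big)\sum_{\nu\in L^\vee/L}\ee(-(\mu,\nu))\,\vartheta_\nu(\tau,\zeta).
\end{equation}

We take $c_1=c$, $c_2=\gamma c$ and $\zeta=zy$. As $y$ is orthogonal to $c_1$ and $c_2$, the shift by $v^{-1}\mathrm{Im}\,\zeta$ has no effect. Write $E_c(x)=\sgn(x,c)-r_c(x)$, so that $|r_c(x)|\leq\exp(-\pi v(x,c)^2)$. The form $Q(x)+(x,c)^2/2$ is positive definite. Hence
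$$
\sum_{x\in L^\vee}r_c(x)\,w(x,y)\,q^{T(x,y)}
$$
converges absolutely. This sum does not change when $c$ is replaced by $\gamma c$, as one sees by substituting $\gamma x$ for $x$. The two remainders therefore cancel, and
$$
\Psi_{y,\gamma}(w)=\frac12\,\ee(m\tau')\sum_\mu w(\mu,y)\,\vartheta_\mu(\tau,zy).
$$
So $\Psi_{y,\gamma}(w)$ is holomorphic, and \eqref{eq:zwegers} gives equivariance for $\sigma$. Equivariance for $n(b)$ is clear. For $m(u)$ with $u$ lower triangular and unipotent, it follows from the substitution $x\mapsto x+\lambda y$, which changes neither sign in \eqref{eq:psi}.

If $x$ contributes to \eqref{eq:psi}, then $x\notin\Q y$ and $x$ is orthogonal to a point of the segment from $c$ to $\gamma c$. That point is also orthogonal to $y$, so $T(x,y)>0$. By equivariance, $\Psi_{y,\gamma}(w)$ is invariant under $J\cap\Gamma(N)$ and holomorphic at every cusp. Finally, its Fourier coefficients lie in $R$, because the difference of the two signs is $0$ or $\pm2$.
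\end{proof}

\section{The generating series of special cycles}\label{sec:cycles}
We keep the notation of \textsection\ref{sec:theta}. For $\bx=(x,y)$ with $T(\bx)>0$, let $\HH_\bx$ be the submanifold of $\HH^n$ orthogonal to $x$ and $y$, co-oriented by the ordered pair $(x,y)$. For $w\in W$ and $T>0$, the \textit{special cycle}
$$
Z(T,w):=\sum_{\bx\in(L^\vee)^2,\ T(\bx)=T}w(\bx)\,\HH_\bx
$$
is locally finite and $\Gamma$-invariant. We use the same symbol for its class in $A:=H^2(\Gamma\backslash\HH^n,R)$, which is a finitely generated $R$-module.

\begin{proof}[Proof of Theorem \ref{thm:modularity}]
We verify the two hypotheses of Theorem \ref{thm:formal} for $f_w:=\Theta_w$.

For the first, the case of $n(b)$ is clear. For $u\in\GL_2(\Z)$, we have $T(\bx u)=T(\bx)\circ u$ and $\HH_{\bx u}=\det(u)\HH_\bx$. Hence
$$
\Theta_w|m(u)=\det(u)^{k+1}\sum_\bx w(\bx u^{-1})\,\HH_\bx\,q^{T(\bx)}=\Theta_{w|m(u)}.
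$$

For the second, put $\phi_0:=0$ and fix $m>0$. The vectors $y\in L^\vee$ with $Q(y)=m$ form finitely many $\Gamma$-orbits. For each of them, $\Gamma_y\backslash\HH_y\to\Gamma\backslash\HH^n$ is a proper immersion co-oriented by $y$, so there is a Gysin map
$$
i_y:\Hom(\Gamma_y,R)=H^1(\Gamma_y\backslash\HH_y,R)\longrightarrow A.
$$
For $T=[a,b,m]>0$, grouping the pairs $(x,y)$ by the orbit of $y$ gives $Z(T,w)=\sum_yi_y(Z_y(T,w))$. Here $y$ runs over representatives of the orbits, and
$$
Z_y(T,w):=\sum_{x\in L^\vee,\ T(x,y)=T}w(x,y)\,\HH_{(x,y)}
$$
is a cycle of codimension one in $\HH_y$, co-oriented by $x$. The value of its class on $\gamma\in\Gamma_y$ is the signed number of its crossings with the segment from $c$ to $\gamma c$. This is exactly the coefficient of $q^T$ in $\Psi_{y,\gamma}(w)$.

The group $\Gamma_y$ is arithmetic, hence finitely generated. Choose elements $\gamma_{y,j}$ forming a basis of its largest torsion-free abelian quotient, and let $\alpha_{y,j}\in\Hom(\Gamma_y,\Z)$ be the dual basis. Since $R$ is torsion-free, every $\alpha\in\Hom(\Gamma_y,R)$ equals $\sum_j\alpha(\gamma_{y,j})\alpha_{y,j}$. So the part of $\Theta_w$ of index $m$ is the expansion of
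$$
\phi_m(w):=\sum_{y}\sum_j\Psi_{y,\gamma_{y,j}}(w)\otimes i_y(\alpha_{y,j})\in J_{k,m}(A).
$$
The classes $i_y(\alpha_{y,j})$ do not depend on $w$, so $\phi_m$ is $J$-equivariant by Proposition \ref{prop:jacobi}.

Theorem \ref{thm:formal} now gives modularity and equivariance. The form $\Theta_w$ is cuspidal because each translate $\Theta_{w|\gamma}$ involves only $T>0$.
\end{proof}

\section{Hecke operators}\label{sec:hecke}
We now return to the Bianchi orbifold $Y$, and write $\chi$ for the quadratic character of $F$. Let $V$ be the space of Hermitian $2\times2$ matrices over $F$ with $Q:=-\det$, and let $L$ be the lattice of matrices with entries in $\cO$. It has signature $(3,1)$, determinant $d_F$ and level $|d_F|$. We identify $\HH$ with the set of positive definite Hermitian matrices of determinant $1$. An element $g$ of $\GL_2$ over $F$ acts on $V$ by $x\mapsto gx\,{}^t\bar g$, multiplying $Q$ by $\Nm(\det g)$.

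Let $M$ be a power of $\Delta$ and put $N:=M^2|d_F|$. Let $w:(L/ML)^2\to\Z$ be invariant under $K$ and under scalars in $\widehat\Z^\times$. For $g\in\GL_2(\A_{F,f})$, let $r_g$ be the norm of the fractional ideal generated by $\det g$, and put
$$
L_g:=V\cap g\widehat L,\qquad Q_g:=Q/r_g,\qquad w_g(\bx):=w(g^{-1}\bx).
$$
Then $(L_g,Q_g)$ is an even lattice with the same determinant and level as $L$. Changing $g$ on the right by the centre or by $K$ only rescales this triple by a positive rational number. So the stabilizer of $\HH\times\{gK\}$ in $\PGL_2(F)$ acts, after such a rescaling, as a subgroup of finite index of $\mathrm{O}^+(L_g)$ that preserves $w_g$.

We apply Theorem \ref{thm:modularity} on each component of $Y$, to the lattice $ML_g$ and the function $w_g$ extended by zero. Summing over the components, we obtain a cusp form $\Theta_w$ of weight two with coefficients in $H^2(Y,R_N)$. Let $\gamma_a\in\Gamma_0(N)$ have upper left block $a$ modulo $N$. The classical transformation formula for theta series \cite[Ch.~1]{An} states that
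\begin{equation}\label{eq:diamond}
(w_g|\gamma_a)(\bx)=\chi(\det a)\,w_g(\bx a^{-1}).
\end{equation}
In particular, $\Theta_w$ has level $\Gamma_1(N)$.

It is convenient to index the coefficients of a form $f$ of level $\Gamma_1(N)$ by triples $(\Lambda,T,\beta)$. Here $\Lambda$ is an oriented lattice of rank two, $T$ is a quadratic form on it, and $\beta$ is an ordered basis of $\Lambda/N\Lambda$. Choose a positive basis $\mathbf b$ of $\Lambda$ and write $\beta=\mathbf ba^{-1}$. We let $c_f(\Lambda,T,\beta)$ be the coefficient of $f|\gamma_a$ at the form $T$ written in the basis $\mathbf b$, and we put $\chi(\Lambda,\beta):=\chi(\det a)$. Neither depends on $\mathbf b$. By \eqref{eq:diamond}, the coefficient of $\Theta_w$ is the class of the cycle whose part on $\HH\times\{g\}$ is
\begin{equation}\label{eq:coefficient}
\chi(\Lambda,\beta)\sum_{\xi:(\Lambda,T)\to(L_g,Q_g)}w_g(\xi\beta)\,\HH_\xi.
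\end{equation}
The sum is over isometric embeddings, and $\HH_\xi$ is co-oriented by the orientation of $\Lambda$.

Let $\ell\nmid N$ be a prime, and define $\br\ell$ by $c_{\br\ell f}(\Lambda,T,\beta):=c_f(\Lambda,T,\ell\beta)$. In weight two, the spinor polynomial is
$$
\cQ_\ell(X)=1-T(\ell)X+S(\ell)X^2-\ell\br\ell T(\ell)X^3+\ell^2\br\ell^2X^4,
$$
where $S(\ell):=\ell\,T_1(\ell^2)+\ell^{-1}(\ell^2+1)\br\ell$ and $T_1(\ell^2)$ is the double coset of $\diag(1,\ell,\ell^2,\ell)$. For integral $T$, the usual upper triangular coset representatives \cite{An, HW} give
\begin{align}
c_{T(\ell)f}(\Lambda,T,\beta)&=c_f(\Lambda,\ell T,\beta)+\sum_{[\Lambda':\Lambda]=\ell}c_f(\Lambda',\ell T,\beta)+\ell\,c_f(\ell^{-1}\Lambda,\ell T,\beta),\label{eq:T}\\
c_{S(\ell)f}(\Lambda,T,\beta)&=\sum_{[\Lambda:\Lambda']=\ell}c_f(\Lambda',T,\ell\beta)+(\nu+\ell-1)\,c_f(\Lambda,T,\ell\beta)+\ell\sum_{[\Lambda':\Lambda]=\ell}c_f(\Lambda',T,\ell\beta).\label{eq:S}
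\end{align}
Here $\nu$ is the number of lines of $\Lambda/\ell\Lambda$ on which $T$ vanishes. These formulas have integer coefficients, and we use them to define the operators for every coefficient module.

\begin{thm}\label{thm:hecke}
For every prime $\ell\nmid N$, we have $\cQ_\ell(X)\Theta_w=\cP_\ell(X)\Theta_w$.
\end{thm}

This is an instance of Eichler's commutation relation (cf.\ \cite{HST} for automorphic forms). We need it as an identity of cycles, so we carry out the count. Recall that an \textit{$\ell$-neighbour} of $L_g$ is an even lattice $L'\subset(V,Q_g)$ such that $L'\cap L_g$ has index $\ell$ in both $L'$ and $L_g$. Neighbours correspond bijectively to the isotropic lines of $L_g/\ell L_g$: the image of $L'\cap L_g$ is the orthogonal complement of the line. The quadratic space $L_g/\ell L_g$ is split if and only if $\chi(\ell)=1$. Put $T_{(\ell)}:=\prod_{\fl\mid\ell}T_\fl$.

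\begin{lem}\label{lem:bianchi}
The operators on $H^2(Y,R_N)$ act on \eqref{eq:coefficient} as follows.
\begin{enumerate}
\item If $\ell$ splits, then $T_\fl+T_{\bar\fl}$ replaces $(L_g,Q_g)$ by the sum of the $(L'',Q_g/\ell)$, where $L''$ runs over the preimages of the totally isotropic planes of $L_g/\ell L_g$.
\item The operator $T_{(\ell)}$ replaces $L_g$ by the sum of its $\ell$-neighbours.
\end{enumerate}
\end{lem}
\begin{proof}
The operator of a double coset $\bigsqcup hK$ sends a cycle to the cycle whose part at $g$ is the sum of its parts at the $gh$. As $h$ is trivial at the primes dividing $M$, the functions $w_{gh}$ and $w_g$ agree.

If $\ell$ splits, then $L\otimes\Z_\ell\simeq M_2(\Z_\ell)$ with the action $x\mapsto h_1x\,{}^th_2$. The cosets for $T_\fl$ give the preimages of the $\ell+1$ planes in one ruling, and those for $T_{\bar\fl}$ give the other ruling. Since $r_{gh}=\ell r_g$, this proves (1).

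The operator $T_{(\ell)}$ is the double coset of $h=\diag(\ell,1)$. This element multiplies the four entries of $x$ by $\ell^2,\ell,\ell,1$. So $L_{gh}=\ell L'$ for a neighbour $L'$, and $r_{gh}=\ell^2r_g$. The group $\GL_2(\cO\otimes\Z_\ell)$ is transitive on isotropic lines. Their number is $(\ell+1)^2$ if $\ell$ splits and $\ell^2+1$ otherwise, which is also the number of cosets. As $w$ is invariant under scalars, (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
Write $\chi:=\chi(\ell)$. The invariance of $w$ under scalars gives $\br\ell\Theta_w=\Theta_w$. So it suffices to prove that
\begin{equation}\label{eq:relations}
T(\ell)\Theta_w=\begin{cases}(T_\fl+T_{\bar\fl})\Theta_w&\text{if }\chi=1,\\0&\text{if }\chi=-1,\end{cases}
\qquad\text{and}\qquad
S(\ell)\Theta_w=\big(\chi T_{(\ell)}+(1+\chi)\ell\big)\Theta_w.
\end{equation}
Fix $g$ and $(\Lambda,T,\beta)$. On both sides we compare the multiplicities of each term $\chi(\Lambda,\beta)w_g(\xi\beta)\HH_\xi$. Note that $\chi(\Lambda',\beta)=\chi\cdot\chi(\Lambda,\beta)$ whenever one of $\Lambda,\Lambda'$ has index $\ell$ in the other. If $\xi\Lambda\subseteq L_g$, we let $\bar\Lambda$ be the image of $\Lambda$ in $L_g/\ell L_g$, and we let $s$ be the number of lines in the kernel of $\xi$ modulo $\ell$.

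For the first relation, the terms correspond to embeddings $\xi:(\Lambda,\ell T)\to(L_g,Q_g)$, so $\bar\Lambda$ is totally isotropic. By \eqref{eq:T}, the multiplicity on the left is
$$
1,\qquad 1+\chi,\qquad 1+\chi(\ell+1)+\ell
$$
when $\dim\bar\Lambda=2,1,0$, respectively. If $\chi=-1$, the first case does not occur and the other two numbers vanish. If $\chi=1$, we obtain $1$, $2$ and $2\ell+2$. These count the totally isotropic planes containing $\bar\Lambda$, as required by Lemma \ref{lem:bianchi}(1).

For the second relation, the terms correspond to embeddings $\xi:(\Lambda,T)\to(V,Q_g)$ that are integral away from $\ell$. Let $i$ be the number of neighbours containing $\xi\Lambda$.
\begin{itemize}
\item Suppose that $\xi\Lambda\not\subseteq L_g$. By \eqref{eq:S}, the multiplicity on the left is $\chi$ if $\xi\Lambda\cap L_g$ has index $\ell$ in $\xi\Lambda$, and is $0$ otherwise. In the latter case $i=0$. In the former, choose $v\in\xi\Lambda\setminus L_g$. The only neighbour containing $v$ is $\Z v+\{x\in L_g:(x,v)\in\Z\}$, and it contains $\xi\Lambda$ because $T$ is integral. So $i=1$. In both cases the multiplicity is $\chi i$, as required.

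\item Suppose that $\xi\Lambda\subseteq L_g$. Then $i$ is the number of isotropic lines in $\bar\Lambda^\perp$. By \eqref{eq:S} and Lemma \ref{lem:bianchi}(2), we must check that
$$
\chi(\ell+1)+(\nu+\ell-1)+\chi\ell s=\chi i+(1+\chi)\ell.
$$
This follows from the table below.
$$
\begin{array}{l|c|c|c|c}
\bar\Lambda&s&\nu&i\text{ for }\chi=1&i\text{ for }\chi=-1\\\hline
\text{zero}&\ell+1&\ell+1&(\ell+1)^2&\ell^2+1\\
\text{anisotropic line}&1&1&\ell+1&\ell+1\\
\text{isotropic line}&1&\ell+1&2\ell+1&1\\
\text{plane}&0&\nu&\nu&2-\nu
\end{array}
$$
For the last row, a non-degenerate plane and its complement have the same type exactly when $\chi=1$. A plane with a one-dimensional radical has $\nu=i=1$. A totally isotropic plane occurs only when $\chi=1$, and it is its own complement.\qedhere
\end{itemize}
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
It remains to choose $w$. Write $\cO=\Z[\varpi]$, put $x(b):=\left(\begin{smallmatrix}0&b\\\bar b&0\end{smallmatrix}\right)$, and let $\bx_0:=(x(1),x(\varpi))$ and $T_0:=T(\bx_0)$. Then $\HH_{\bx_0}$ is the geodesic joining $0$ to $\infty$. With $\Gamma:=\PGL_2(F)\cap K$, the winding element is the class of $\sum_{\gamma\in\Gamma}\gamma\HH_{\bx_0}$ on the component of $g=1$.

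Let $w$ be the characteristic function of the $K$-orbit of $\bx_0$ modulo $M$, where we let $K$ act through its preimage $\widetilde K$ in $\GL_2(\widehat\cO)$. It is invariant under scalars, since $\diag(u,1)\bx_0=u\bx_0$ for $u\in\widehat\Z^\times$.

\begin{prop}\label{prop:winding}
If $M$ is a sufficiently large power of $\Delta$, then the coefficient of $q^{T_0}$ in $\Theta_w$ is $e$.
\end{prop}
\begin{proof}
Let $\Omega$ be the variety of pairs $\bx$ such that $T(\bx)$ is a non-zero multiple of $T_0$. We first show that $\GL_2(F)$ is transitive on $\Omega(\Q)$. The orthogonal complement of such a pair is a hyperbolic plane, by its discriminant. Its isotropic lines are spanned by matrices $v\,{}^t\bar v$, and we can move them to the two diagonal axes. The pair becomes $(x(b_1),x(b_2))$, where $b_2/b_1$ has the same trace and norm as $\varpi$. After applying an antidiagonal matrix if necessary, we get $b_2/b_1=\varpi$. Then $\diag(b_1^{-1},1)$ moves the pair to $\bx_0$. The stabilizer of $\bx_0$ is the torus of matrices $\diag(a,\bar a^{-1})$.

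The same argument applies over every $\Q_\ell$. For $\ell\nmid\Delta$, it also applies over $\Z_\ell$, to the integral pairs for which the multiple is a unit. For $\ell\mid\Delta$, the orbit of $\bx_0$ under $\widetilde K_\ell$ is open in $\Omega(\Q_\ell)$. Hence, for large $M$, the pairs contributing to the coefficient on $\HH\times\{g\}$ are exactly those with Gram form $T_0$ for $Q_g$ and with $g^{-1}\bx\in\widetilde K\bx_0$.

Write such a pair as $\bx=\gamma\bx_0$ with $\gamma\in\GL_2(F)$. Then $g\in\gamma\diag(a,\bar a^{-1})\widetilde K$ for some finite id\`ele $a$. In $\PGL_2$ we have $\diag(a,\bar a^{-1})=\diag(a\bar a,1)$, and $a\bar a\in t\widehat\Z^\times$ for some rational $t>0$. Therefore $g\in\gamma\diag(t,1)K$ in $\PGL_2(\A_{F,f})$. So only the component of $g=1$ contributes.

Take $g=1$. Then $\gamma':=\gamma\diag(t,1)$ lies in $\Gamma$, and $\bx$ is a positive multiple of $\gamma'\bx_0$. As $T(\bx)=T_0$, the pair $\bx$ is the image of $\bx_0$ under the isometry of $L$ attached to $\gamma'$. Conversely, every such image contributes. Finally, an element of $\Gamma$ whose isometry fixes $\bx_0$ has the form $\diag(t,1)$ with $t>0$ rational, so it is trivial. The coefficient is therefore the class of $\sum_{\gamma\in\Gamma}\gamma\HH_{\bx_0}$.
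\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $M$ as in Proposition \ref{prop:winding}, $N:=M^2|d_F|$ and $\Theta:=\Theta_w$. Assertion (1) is that proposition, and assertion (2) is Theorem \ref{thm:hecke}.

Now let $\m$ be as in the statement. Let $A\subseteq H^2(Y,R_N)$ be the $\T\otimes R_N$-submodule generated by the Fourier coefficients of $\Theta$. By the $q$-expansion principle, $\Theta$ has coefficients in $A$. The ring $R_N$ is faithfully flat over $\Z[1/N]$ and $N\notin\m$, so $e$ is non-zero in $A_\m$. As $A$ is finitely generated, there is a maximal ideal $\mathfrak M$ of $\T\otimes R_N$ above $\m$ with $A/\mathfrak MA\neq0$. Let $\kappa$ be its residue field, and choose a non-zero $\T\otimes R_N$-linear map $\varphi:A\to\kappa$.

Then $\varphi(\Theta)$ is a cusp form of weight two and level $\Gamma_1(N)$ over $\kappa$. It is non-zero, because the coefficients of $\Theta$ generate $A$. By (2), the operator $\cQ_\ell(X)$ acts on it as $\cP_\ell(X)\bmod\m$ for every $\ell\nmid\Delta$.
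\end{proof}

\begin{rem}\label{rem:other}
The last proof uses only that some coefficient of $\Theta_w$ is non-zero at $\m$. So the winding element can be replaced by any special cycle \eqref{eq:coefficient}, for any $w$ as in \textsection\ref{sec:hecke}.
\end{rem}

\begin{rem}
Special cycles do carry torsion, as the following variant of Mazur's winding homomorphism \cite{Ma} shows. Take $F=\Q(i)$, $\fn=(5+2i)$ and $\lambda=2+i$, and invert $6$. The class $e':=(T_{(\lambda)}-6)e$ is the sum of the four closed symbols $\{j/\lambda,0\}$ with $j\not\equiv0\pmod\lambda$. There is no rational cuspidal homology at this level \cite{Cr}, so $e'$ is torsion. The character $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto(d/a)^4\in\F_{29}^\times$ of $\Gamma$ has order $7$ and is trivial on the stabilizers of the cusps. Its value on $e'$ is $\lambda^{\pm32}$, which is not $1$ since $\lambda\equiv14\pmod\fn$. Thus $(T_{(\lambda)}-6)\Theta$ has a Fourier coefficient of finite order divisible by $7$. This coefficient is invisible to the theta lift with complex coefficients.
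\end{rem}

\begin{thebibliography}{99}
\bibitem{An} A. N. Andrianov, \textit{Quadratic forms and Hecke operators}, Grundlehren Math. Wiss. 286, Springer, 1987.
\bibitem{BDPS} T. Berger, L. Demb\'el\'e, A. Pacetti and M. H. \c{S}eng\"un, \textit{Theta lifts of Bianchi modular forms and applications to paramodularity}, J. London Math. Soc. 92 (2015).
\bibitem{Br} J. H. Bruinier, \textit{Vector valued formal Fourier--Jacobi series}, Proc. Amer. Math. Soc. 143 (2015).
\bibitem{BR} J. H. Bruinier and M. Westerholt-Raum, \textit{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015).
\bibitem{BR2} J. H. Bruinier and M. Raum, \textit{Formal Siegel modular forms for arithmetic subgroups}, Trans. Amer. Math. Soc. Ser. B 11 (2024).
\bibitem{CV} F. Calegari and A. Venkatesh, \textit{A torsion Jacquet--Langlands correspondence}, Ast\'erisque 409 (2019).
\bibitem{Cr} J. E. Cremona, \textit{Hyperbolic tessellations, modular symbols, and elliptic curves over complex quadratic fields}, Compositio Math. 51 (1984).
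\bibitem{FC} G. Faltings and C.-L. Chai, \textit{Degeneration of abelian varieties}, Springer, 1990.
\bibitem{FM} M. Flores Mart\'inez, \textit{Modularity of formal Fourier--Jacobi series from a cohomological point of view}, preprint.
\bibitem{HW} J. L. Hafner and L. H. Walling, \textit{Explicit action of Hecke operators on Siegel modular forms}, J. Number Theory 93 (2002).
\bibitem{HST} M. Harris, D. Soudry and R. Taylor, \textit{$l$-adic representations associated to modular forms over imaginary quadratic fields. I}, Invent. Math. 112 (1993).
\bibitem{Ig} J. Igusa, \textit{Arithmetic variety of moduli for genus two}, Ann. of Math. 72 (1960).
\bibitem{Kr} J. Kramer, \textit{An arithmetic theory of Jacobi forms in higher dimensions}, J. reine angew. Math. 458 (1995).
\bibitem{KM} S. Kudla and J. Millson, \textit{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).
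\bibitem{Ma} B. Mazur, \textit{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).
\bibitem{Ra} M. Westerholt-Raum, \textit{Formal Fourier Jacobi expansions and special cycles of codimension two}, Compositio Math. 151 (2015).
\bibitem{Sch} P. Scholze, \textit{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem{Zh} W. Zhang, \textit{Modularity of generating functions of special cycles on Shimura varieties}, Ph.D. thesis, Columbia University, 2009.
\bibitem{Zw} S. Zwegers, \textit{Mock theta functions}, Ph.D. thesis, Utrecht University, 2002.
\end{thebibliography}

\end{document}
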